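\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\title{On disconnected isentropes of real H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{question}{Question}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Wc}{\mathcal W}
\newcommand{\htop}{\mathrm{h}_{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\maketitle

\begin{abstract}
  We prove that the topological entropy of the real H\'enon family is
  not monotone in Milnor's sense: its level sets in the parameter
  plane need not be connected. For a generic level between
  $\log\frac{1+\sqrt5}2$ and $\log 2$ the level set has infinitely
  many connected components. We also show that for every sufficiently
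  small non-zero Jacobian the entropy is not a monotone function of
  the remaining parameter.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The subject of this paper is the topological entropy $h(a,b)$ of the
real H\'enon map
$$
H_{a,b}(x,y)=(x^2-a-by,\;x)
$$
as a function of the parameters. The level sets of this function are
called \emph{isentropes}.

When $b=0$ the dynamics reduces to that of $f_a(x)=x^2-a$, and the
entropy is a non-decreasing function of $a$, see \cite{MTh}. For
families with several parameters Milnor \cite{Mi1} proposed to
understand monotonicity as the connectedness of isentropes, and he
conjectured that it holds for real polynomials with real critical
points. This was proved by Milnor and Tresser \cite{MTr} in degree
three and by Bruin and van Strien \cite{BvS} in all degrees. Kozlovski
\cite{Ko} found a shorter proof and extended the result to polynomial
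maps of several intervals. His theorem covers compositions of
quadratic maps, which arise as limits of renormalisations of H\'enon
maps with small Jacobian. The corresponding problem for the H\'enon
family itself is posed in Ishii's section of the problem list
\cite[Section~7]{Problems}:

\begin{question}
  Are the isentropes of the real H\'enon family connected?
\end{question}

The answer is positive for the maximal level $\log2$, by the work of
Bedford and Smillie \cite{BS} for small $b$ and of Arai and Ishii
\cite{AI} for all $b$. For the piece-wise linear Lozi family, Ishii
and Sands \cite{IS} proved monotonicity near the tent maps. In the
opposite direction, Kan, Ko\c{c}ak and Yorke \cite{KKY} showed that
periodic orbits are both created and destroyed when a homoclinic
tangency unfolds. Their theorem is sometimes quoted as a statement
about entropy but, as is pointed out in \cite{AI}, it concerns
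individual orbits. In any case, the behaviour of entropy along lines
cannot settle the question. The entropy of cubic polynomials is not
monotone in a single critical value \cite{BvS2}, and yet their
isentropes are connected.

We will show that the answer is negative. The obstruction is of the
following kind.

\begin{definition}
  A closed topological disc $\Wc$ in the parameter plane is a
  \emph{well} if $h$ is continuous on $\Wc$ and
  $\min_\Wc h<\min_{\partial\Wc}h$. The interval
  $[\min_\Wc h,\min_{\partial\Wc}h)$ is the \emph{range} of the well.
\end{definition}

If a level belongs to the range of $\Wc$, then its isentrope meets
$\Wc$ and misses $\partial \Wc$, so it has a compact component inside
$\Wc$. A well also rules out any continuous change of parameters after
which the entropy would be monotone in one of them. We will construct
wells arbitrarily close to the line $b=0$, on both sides of it, and
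there will be enough of them to give a generic isentrope of large
entropy infinitely many components.

Here is the mechanism. For small $b$ the unstable manifolds of
$H_{a,b}$ fold near $x=0$, and the position of the tip of a fold
depends on its past. The last symbol of the past splits the tips into
two groups at a distance of order $b$. The symbol before it splits
each group in two at a distance of order $b^2$. We look at a
renormalisation window of size $b^2$, where all four groups are
visible. After rescaling we see a quadratic map of four intervals, a
multi-interval map in the sense of \cite{Ko}. The H\'enon family can
move only two of its four critical values independently, and we
arrange that the parameters for which all four are trapped form a
bounded lens. The orbits which avoid the trap form a hyperbolic set
which persists in a neighbourhood of the lens. Whichever way one
leaves the lens, some fold sticks out of the trap and creates new
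homoclinic orbits, so the entropy goes up.

The windows we use are Milnor's swallows \cite{Mi1}. Their existence
in the H\'enon family was proved by Berger \cite{Be}, and
Lemma~\ref{lm:return} below is a version of his renormalisation. What
we add to it is the position of the two groups of folds which take no
part in the renormalised dynamics. Our proof of that lemma adapts the
similarity argument of Tan Lei \cite{Tan}, and the hyperbolicity
estimates use the bound periods of Benedicks and Carleson \cite{BC}.
No computer assistance is needed.

The theorems are stated in Section~\ref{sec:results}.
Section~\ref{sec:model} describes the multi-interval model, and
Sections~\ref{sec:base} and~\ref{sec:link} find it in the H\'enon
family. In Sections~\ref{sec:hyp} and~\ref{sec:entropy} we show that
the model tells when the entropy increases. The theorems are deduced
in Sections~\ref{sec:main} and~\ref{sec:fixed}. Two standard facts
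about entropy are kept for the Appendix.

\section{Wells of entropy}
\label{sec:results}

An orbit of $H_{a,b}$ will be written as $(x_k,x_{k-1})$, so that
$x_{k+1}=x_k^2-a-bx_{k-1}$. By $h(a,b)$ we mean the entropy of
$H_{a,b}$ on the compact set of points with bounded two-sided orbits.
In particular, $h(a,0)=\htop(f_a)$. The function $h$ is continuous on
$[1,2]\times[-\frac1{10},\frac1{10}]$ (Lemma~\ref{lm:cont}), and all
our constructions take place in this rectangle.

Put $\varphi=\frac{1+\sqrt5}2$. Let $a_*=1.7548\ldots$ be the
parameter for which the critical point of $f_a$ has period three. Then
$h(a_*,0)=\log\varphi$ and $h(2,0)=\log2$.

\begin{theorem}\label{th:wells}
  Let $J\subset(a_*,2)$ be an open interval on which $h(\cdot,0)$ is
  not constant. For every $\eps>0$ each of the rectangles
  $J\times(0,\eps)$ and $J\times(-\eps,0)$ contains a well. The
  minimum of $h$ over this well is attained on a set with non-empty
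  interior.
\end{theorem}

\begin{theorem}\label{th:components}
  The isentrope $\{(a,b)\in\R^2:\,h(a,b)=s\}$ is disconnected for all
  $s$ in an open and dense subset of $(\log\varphi,\log2)$. For all
  $s$ in a dense $G_\delta$ subset of this interval and all $\eps>0$
  it has infinitely many compact connected components in each of the
  strips $0<b<\eps$ and $-\eps<b<0$.
\end{theorem}

The same method applies to lines of constant Jacobian, and no small
value of $b\ne0$ has to be excluded.

\begin{theorem}\label{th:fixed}
  Let $J$ be as in Theorem~\ref{th:wells}. For every sufficiently
  small $b\ne0$ there are $a_1<a_2<a_3$ in $J$ such that
  $h(a_1,b)>h(a_2,b)$ and $h(a_3,b)>h(a_2,b)$.
\end{theorem}

The bound $\log\varphi$ guarantees that three of the four groups of
folds are present in the chaotic part of the dynamics. We make no
claim about lower levels.

\section{Multi-interval model}
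\label{sec:model}

A \emph{class} is a pair of signs $c=(\omega,\omega')$. Suppose that
to each sign $\omega$ we have assigned a class $\tau(\omega)$. We
write $\tau c=\tau(\omega)$ if $c=(\omega,\omega')$. Given four
numbers $A_c$, the \emph{model} is the map of four copies of $\R$,
labelled by the classes, which sends the copy $c$ to the copy $\tau c$
by
$$
U\mapsto U^2+A_c .
$$

\begin{definition}
  A \emph{frame} of the model is a collection of numbers
  $p_c>\frac12$ such that $p_c^2+A_c=p_{\tau c}$ for all $c$. A model
  with a frame is \emph{closed} if $A_c>-p_{\tau c}$ for all $c$. It
  is \emph{leaking} if $A_c<-p_{\tau c}$ for some $c\ne(+,+)$.
\end{definition}

Thus a closed model maps the union of the four intervals $[-p_c,p_c]$
to itself. The following example is the source of the wells. Take
\begin{equation}\label{eq:swallow}
  \tau(+)=(-,+),\qquad \tau(-)=(+,-),
\end{equation}
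fix $d_+,d_-\ge0$, and consider the two-parameter family of models in
which
\begin{equation}\label{eq:offset}
  A_{(\omega,\omega)}=A_{(\omega,-\omega)}-d_\omega,\qquad \omega=\pm .
\end{equation}

\begin{lemma}\label{lm:lens}
  Let $1.8\le d_-\le1.85$ and $0\le d_+\le0.03$. The plane of
  parameters $(A_{(-,+)},A_{(+,-)})$ contains a closed topological
  disc on which the model has a continuously varying frame, such that
  the model is leaking on the whole boundary and is closed on a
  non-empty open subset.
\end{lemma}

\begin{proof}
  For $(p,q)\in[0.51,2]\times[1,2]$ put $A_{(-,+)}=q-p^2$ and
  $A_{(+,-)}=p-q^2$. This map is injective. Indeed, if $(p,q)$ and
  $(p',q')$ have the same image, then $q-q'=(p+p')(p-p')$ and
  $p-p'=(q+q')(q-q')$, while $(p+p')(q+q')>1$. A frame is given by
  $$
  p_{(-,+)}=p,\quad p_{(+,-)}=q,\quad p_{(-,-)}=\sqrt{p^2+d_-},\quad
  p_{(+,+)}=\sqrt{q^2+d_+}.
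  $$
  The model is closed if $p^2+d_-<2q$ and $q^2+d_+<2p$. This is the
  case near $(p,q)=(0.8,1.25)$. It is leaking if
  $$
  p^2+d_->2q\qquad\mbox{or}\qquad q^2>2p .
  $$
  The first of these inequalities holds if $q\le1.02$ or $p=2$. The
  second one holds on the rest of the boundary of the rectangle.
\end{proof}

\section{Admissible quadratic maps}
\label{sec:base}

Let $a_0\in(a_*,2)$, $f=f_{a_0}$ and $v_k=f^k(0)$. Then
$\sqrt{a_0}<v_2<a_0$. The interval $I=[v_1,v_2]$ is invariant. Its
interior contains the negative fixed point $o_1$, the point $-o_1$,
and the orbit of period two, which has a positive point $o_2$. The
multipliers of $o_1$ and $o_2$ are $\lambda_1=1-\sqrt{1+4a_0}$ and
$\lambda_2=4(1-a_0)$.

\begin{definition}
  The parameter $a_0$ is \emph{admissible} if
  \begin{enumerate}
  \item the critical point of $f$ is strictly preperiodic;
  \item every subinterval of $I$ is mapped onto $I$ by some iterate of
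    $f$;
  \item the group $\Z\log|\lambda_1|+\Z\log|\lambda_2|$ meets every
    interval of length $10^{-3}$.
  \end{enumerate}
\end{definition}

The entropies of admissible parameters are dense in
$(\log\varphi,\log2)$. Indeed, it is well known that tent maps with
slopes in $(\sqrt2,2)$ have the second property, that the turning
point is strictly preperiodic for a dense set of slopes, and that
every tent map with these two properties is conjugate to a quadratic
map, see \cite{MTh,BB}. The third condition fails only if
$\log|\lambda_1|/\log|\lambda_2|$ is a rational number with a bounded
denominator. This ratio is a non-constant analytic function of $a_0$
near $[a_*,2]$, so only finitely many parameters are lost. As
$h(\cdot,0)$ is monotone, every interval $J$ as in
Theorem~\ref{th:wells} contains an admissible parameter.

From now on $a_0$ is admissible. The cycle on which the critical point
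lands is repelling. No point of the set
$$
F=\{v_1,\ v_2,\ 0,\ \sqrt{a_0},\ -\sqrt{a_0}\}
$$
is periodic, because its cycle would have to contain $0$. The four
solutions of $f^2(z)=0$ are
$$
z_c=\omega'\zeta_\omega,\qquad\mbox{where } c=(\omega,\omega'),\quad
\zeta_\omega=\sqrt{a_0+\omega\sqrt{a_0}},
$$
and $f(z_c)=\omega\sqrt{a_0}$. If $c\ne(+,+)$, then $z_c$ is an
interior point of $I$. We call $y$ a \emph{precritical point of order
  $l\ge2$ and class $c$} if $f^{l-2}(y)=z_c$. In this case
$Df^l(y)\ne0$, since $0$ is not periodic. A \emph{regular preimage} of
$y$ is a point $x$ such that $f^l(x)=y$ and $Df^l(x)\neq0$ for some
$l$.

\begin{lemma}\label{lm:regular}
  The regular preimages of any interior point of $I$ are dense in $I$.
\end{lemma}

\begin{proof}
  Since $-o_1$ is a regular preimage of $o_1$, we may assume that the
  given point $y$ differs from $o_1$. The branch
  $g(y)=-\sqrt{a_0+y}$ is strictly decreasing and maps $(v_1,v_2)$ to
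  $(v_1,0)$. A finite orbit of $g$ is a cycle of period at most two
  consisting of negative points, so it is $\{o_1\}$. Hence the
  $g$-orbit of $y$ is infinite and contains a point outside the
  critical orbit. All preimages of this point are regular, and they
  are dense.
\end{proof}

\begin{lemma}\label{lm:dense}
  Let $J\subset I$ be an open interval and $c\ne(+,+)$. For every
  sufficiently large $L$ there is a precritical point $y\in J$ of
  class $c$ and of some order $l$ such that
  $$
  \bigl|\log|Df^l(y)|-L\bigr|<1/200 .
  $$
\end{lemma}

\begin{proof}
  Let $g_1$ and $g_2$ be the contracting inverse branches of $f$ at
  $o_1$ and of $f^2$ at $o_2$, defined on small intervals $J_1$ and
  $J_2$. By Lemma~\ref{lm:regular} there are diffeomorphic inverse
  branches $\chi_1$, $\chi_2$ of iterates of $f$ which map a
  neighbourhood of $o_1$ into $J$ and a neighbourhood of $o_2$ into
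  $J_1$, and there is a precritical point $y_2\in J_2$ of class $c$.
  For large $i$ and $j$ the point
  $y=\chi_1\circ g_1^i\circ\chi_2\circ g_2^j(y_2)$ belongs to $J$ and
  is precritical of class $c$. Since $g_1$ and $g_2$ are linearisable,
  $$
  \log|Df^l(y)|=\mathrm{const}+i\log|\lambda_1|+j\log|\lambda_2|+o(1)
  \quad\mbox{as } i,j\to\infty .
  $$
  Fix $i_0$ so that the error is less than $10^{-3}$ for
  $i,j\ge i_0$. By the third condition of admissibility the sums
  $i\log|\lambda_1|+j\log|\lambda_2|$ with $i,j\ge i_0$ come within
  $10^{-3}$ of every large number.
\end{proof}

\section{A link between H\'enon maps and the model}
\label{sec:link}

Choose $n_0$ so that $v=v_{n_0}$ is periodic. Let $\nu$ be twice its
period and $\lambda=Df^\nu(v)>1$. The index $n$ will always tend to
infinity along the progression $n_0+\nu\Z$. Put
$$
\Delta_k=Df^{k-1}(v_1),\qquad \sigma=\sigma_n=1/\Delta_n .
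$$
Then $|\Delta_k|$ is comparable with $\lambda^{k/\nu}$, and the
numbers $\sigma_n$ form a geometric progression with ratio
$1/\lambda$. Let $\psi(t)=\lim_j f^{j\nu}(v+\lambda^{-j}t)$ be the
Poincar\'e function of $v$. It is entire, $\psi(0)=v$ and
$\psi'(0)=1$. Set $\psi_k=f^k\circ\psi$ and
$$
S=\sum_{k\ge1}\frac1{\Delta_k},\qquad
S'=\sum_{k\ge2}\frac{v_{k-1}}{\Delta_{k+1}} .
$$
The transversality theorem for strictly preperiodic quadratic maps
states that $S\ne0$, see \cite{DH,Le}.

Consider the orbit with parameters $a=a_0+\sigma\alpha$,
$b=\sigma\beta$ which starts with $x_0$ and $x_1=v_1+\sigma u$. Denote
its term $x_{n+k}$ by $\Phi_{n,k}(u,x_0,\alpha,\beta)$.

\begin{lemma}\label{lm:similar}
  For each $k\ge0$ the polynomials $\Phi_{n,k}$ converge locally
  uniformly on $\mathbb C^4$ to $\psi_k(T)$, where
  $$
  T=u+\frac{\beta x_0}{2a_0}-(S-1)\alpha-S'\beta .
  $$
\end{lemma}

\begin{proof}
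  The numbers $w_i=(x_i-v_i)/(\sigma\Delta_i)$ satisfy $w_1=u$ and
  \begin{equation}\label{eq:w}
    w_{i+1}=w_i+\frac{\sigma\Delta_i}{2v_i}\,w_i^2
    -\frac{\alpha+\beta x_{i-1}}{\Delta_{i+1}} .
  \end{equation}
  On a given compact set let $M-1$ be an upper bound for
  $|u|+\sum_i(|\alpha|+|\beta|(3+|x_0|))/|\Delta_{i+1}|$. We have
  $\sum_{i\le n-j\nu}|\sigma\Delta_i|=O(\lambda^{-j})$. So, if $j$ is
  large, induction gives $|w_i|\le M$ and $|x_i-v_i|\le1$ for
  $1\le i\le n-j\nu$. Now sum the equalities (\ref{eq:w}). Replacing
  $x_{i-1}$ by $v_{i-1}$ costs $O(\sigma)$ for each $i\ge2$, and
  $\Delta_2=-2a_0$. Therefore
  $$
  x_{n-j\nu}=v+\lambda^{-j}\bigl(T+O(\lambda^{-j})+O(n\sigma)\bigr).
  $$
  For fixed $j$ the remaining $j\nu+k$ steps converge to the iterate
  $f^{j\nu+k}$. Let first $n$ and then $j$ tend to infinity.
\end{proof}

A \emph{landing of class $c$} is a pair $(t,k)$, where $t\in\R$ and
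$\psi(t)$ is a precritical point of order $k$ and class $c$, such that
$D=\psi_k'(t)\ne0$. Every precritical point close to $v$ gives a
landing. A \emph{scheme} consists of two landings
$(t_\omega,k_\omega)$, $\omega=\pm$. We denote their classes by
$\tau(\omega)$, their derivatives by $D_\omega$, and the first sign of
$\tau(\omega)$ by $\omega^*$. Only two kinds of schemes will be
considered.
\begin{itemize}
\item In a \emph{simple} scheme the two landings coincide. We put
  $\gamma_+=\gamma_-=D_+$.
\item In a \emph{swallow} scheme $t_+\ne t_-$ and $\tau$ is given by
  (\ref{eq:swallow}). We let $\gamma_\omega$ be the real cube root of
  $D_\omega^2D_{-\omega}$.
\end{itemize}
In both cases $\gamma_{\omega^*}D_\omega=\gamma_\omega^2$, and the
image of $\tau$ is a single cycle of $c\mapsto\tau c$.

Fix a scheme. The linear forms
$$
T_\omega(\alpha,\beta)=-S\alpha-(S'+\omega\sqrt{a_0})\beta,
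\qquad\omega=\pm,
$$
are independent because $S\neq0$. Let $(\alpha_\infty,\beta_\infty)$
solve the equations $T_\omega=t_\omega$. Then
$$
\beta_\infty=\frac{t_--t_+}{2\sqrt{a_0}} .
$$
By Lemma~\ref{lm:similar} the left hand sides of the two equations
\begin{equation}\label{eq:centre}
  \Phi_{n,k_\omega}(-\alpha-\omega\sqrt{a_0}\,\beta,\,0,\,\alpha,\,\beta)=0,
  \qquad\omega=\pm,
\end{equation}
converge, with derivatives, to $\psi_{k_\omega}\circ T_\omega$. So
there are real solutions
$(\alpha_n,\beta_n)\to(\alpha_\infty,\beta_\infty)$. For a simple
scheme the two equations agree when $\beta=0$, and we take
$\beta_n=0$. Introduce the rescaled parameter $e=(e_1,e_2)$ by
$$
(a,b)=\mu_n(e)=
(a_0+\sigma\alpha_n+\sigma^2e_1,\ \sigma\beta_n+\sigma^2e_2),
$$
and write $H$ for the corresponding H\'enon map. On the half-plane
$\omega x>0$ we use the coordinates $(U,y)$, where
$$
X=\frac{x^2-a-by}{\sigma},\qquad U=\gamma_\omega(X-X_\omega),\qquad
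X_\omega=\beta_\infty\Bigl(\frac{\omega}{4\sqrt{a_0}}-\frac1{4a_0}\Bigr).
$$
On the same half-plane we set $G=H^{n+k_\omega}$.

\begin{lemma}\label{lm:return}
  Let $e$ and $y$ stay in bounded sets.
  \begin{enumerate}
  \item For bounded $U$ and large $n$ the map $G$ takes values in the
    half-plane $\omega^*x>0$. In the coordinates $(U,y)$ it converges
    locally uniformly, with derivatives, to
    $$
    (U,y)\mapsto\bigl(U^2+A_\omega(e,y),\ z_{\tau(\omega)}\bigr),
    \qquad
    A_\omega(e,y)=\gamma_\omega^2\Bigl(T_\omega(e)
    -\frac{\omega\beta_\infty^2}{2\sqrt{a_0}}\,y\Bigr)+A^0_\omega .
    $$
    The constants $A^0_\omega$ vanish for a simple scheme.
  \item There are $\theta>0$ and $L_0$ such that for large $n$ we have
    $|X\circ G|\ge\frac12|D_\omega|X^2$ whenever
    $L_0\le|X|\le\theta|\sigma|^{-1/2}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Write the initial point as $(x_{-1},x_{-2})$. Then $x_{-2}=y$,
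  $x_0=\sigma X$ and $X\circ G=x_{n+k_\omega}/\sigma$. With
  $\alpha=\alpha_n+\sigma e_1$ and $\beta=\beta_n+\sigma e_2$ we have
  $$
  x_{-1}=\omega\sqrt{a_0+\sigma(\alpha+X+\beta y)},\qquad
  u=\sigma X^2-\alpha-\beta x_{-1}.
  $$
  For bounded $X$ the point $(u,x_0,\alpha,\beta)$ is at a distance
  $O(\sigma)$ from the zero of $\Phi_{n,k_\omega}$ given by
  (\ref{eq:centre}). Taylor's formula and Lemma~\ref{lm:similar} give
  $$
  X\circ G\to D_\omega\Bigl(X^2
  -\frac{\omega\beta_\infty}{2\sqrt{a_0}}(\alpha_\infty+X+\beta_\infty y)
  +\frac{\beta_\infty}{2a_0}X+T_\omega(e)\Bigr).
  $$
  Completing the square and using
  $\gamma_{\omega^*}D_\omega=\gamma_\omega^2$ we obtain the first
  coordinate of the limit. By Lemma~\ref{lm:similar} again,
  $x_{n+k_\omega-1}\to\omega^*\sqrt{a_0}$ and
  $x_{n+k_\omega-2}\to z_{\tau(\omega)}$. All this holds for complex
  values of the variables, so the derivatives converge too.

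  In the second claim $u$ differs from its value in (\ref{eq:centre})
  by $\sigma(X^2+O(X))$, and the other three variables differ from
  theirs by $O(\sigma X)$. If $\theta$ is small, then on the segment
  between the two points
  $|\partial_u\Phi_{n,k_\omega}-D_\omega|\le|D_\omega|/4$, and the
  other partial derivatives are bounded. The mean value theorem
  finishes the proof.
\end{proof}

Remark. For bounded $(U,y)$ the numbers $x_1,\ldots,x_{n+k_\omega-1}$
stay at a definite distance from $0$. Indeed, all but a bounded number
of them are close to the points $v_i$, and the others converge to
iterated preimages of $0$. So $G$ describes the first return to the
folds.

The \emph{model of the scheme} at $e$ is defined by $\tau$ and by the
numbers $A_c(e)=A_\omega(e,z_c)$. It satisfies (\ref{eq:offset}) with
\begin{equation}\label{eq:d}
  d_\omega=\gamma_\omega^2\beta_\infty^2\zeta_\omega/\sqrt{a_0},
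\end{equation}
and $e\mapsto(A_{(-,+)},A_{(+,-)})$ is an affine bijection of the
plane. The next two sections are devoted to the following statement.

\begin{proposition}\label{pr:key}
  Let $E\subset\R^2$ be a compact connected set such that $b\ne0$ on
  $\mu_n(E)$ for large $n$. Suppose that the model of the scheme has a
  frame depending continuously on $e\in E$. Let $E_0\ne\emptyset$ and
  $E_1$ be compact subsets of $E$ on which the model is closed and
  leaking, respectively. Then for every large $n$ there is a number
  $h_n$ such that
  $$
  h\circ\mu_n\ge h_n\ \mbox{ on } E,\qquad
  h\circ\mu_n=h_n\ \mbox{ on } E_0,\qquad
  h\circ\mu_n>h_n\ \mbox{ on } E_1 .
  $$
\end{proposition}

\section{On the orbits which avoid the trap}
\label{sec:hyp}

We keep the assumptions of Proposition~\ref{pr:key}. The index $n$ is
large, and all estimates are uniform in $e\in E$. Notice that $a-a_0$
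and $b$ are $O(\sigma)$.

Fix a number $\rho$ between $a_0$ and the positive fixed point of $f$,
and let $\Sigma=[-\rho,\rho]^2$. The map $f$ sends $[-\rho,\rho]$ into
its interior, and some iterate sends it onto $I$. Hence
$H(\Sigma)\subset\Sigma$, and $H^2(\Sigma)$ lies in the interior of
$\Sigma$. Any bounded orbit satisfies $|x_k|\le3$, and if it never
enters $\Sigma$, then $x_k>\rho$ for all $k$. Two such orbits satisfy
$2\rho\sup|x_k-x_k'|\le(1+|b|)\sup|x_k-x_k'|$, so there is at most
one. Thus $h(a,b)=\htop(H|_\Sigma)$.

Put $r_c=p_c-\delta$. Since $p_c>\frac12$, we can fix $\delta>0$ so
small that
\begin{equation}\label{eq:r}
  r_c>\tfrac12\quad\mbox{and}\quad 0<r_c^2+A_c<r_{\tau c}\quad\mbox{on }E,
  \qquad A_c>-r_{\tau c}\quad\mbox{on }E_0 .
\end{equation}
For $c=(\omega,\omega')$ let $B_c$ and $V_c$ be the parts of the
quadrant $\{\omega x>0,\ \omega'y>0\}$ where $|U|<r_c$ and $|U|<R$,
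respectively. Here $R$ is a large constant which will be chosen below.
We call $B=\bigcup B_c$ the \emph{trap}. On $H(\Sigma)$ we have
$x=f(y)+O(\sigma)$, so a point of $H(\Sigma)$ with $|U|\le R$ lies in
some quadrant $c$ and satisfies
\begin{equation}\label{eq:thin}
  x=\omega\sqrt{a_0}+O(\sigma),\qquad y=z_c+O(\sigma).
\end{equation}
At such a point $U\circ G=U^2+A_c+o(1)$.

Let $\Lambda=\Lambda_e$ be the compact set of points whose two-sided
orbits stay in $\Sigma\setminus B$. By (\ref{eq:r}), the map $G$ sends
$\partial B\cap H(\Sigma)$ into $B$. So $\Lambda$ is contained in the
interior of $\Sigma\setminus B$.

Tangent vectors along an orbit will be written as
$(\xi_k,\xi_{k-1})$, where
$$
\xi_{k+1}=2x_k\xi_k-b\xi_{k-1}.
$$
For a small constant $\eta$ we call a non-zero vector
\emph{horizontal} if $|\sigma\xi_{k-1}|\le\eta|\xi_k|$. This cone is
very wide: a vector outside it is almost vertical.

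\begin{lemma}\label{lm:cone}
  Choose successively $R$ large, $\eps$ small, $\eta$ small and $n$
  large. Let $(x_k,x_{k-1})$, $k\ge0$, be an orbit in
  $\Sigma\setminus B$ with $|x_0|,|x_1|\ge\eps$, and let
  $(\xi_0,\xi_{-1})$ be horizontal. Then $(\xi_k,\xi_{k-1})$ is
  horizontal whenever $|x_{k-1}|\ge\eps$. Its norm grows exponentially
  in $k$, with constants which may depend on $n$ but not on the orbit
  or the vector.
\end{lemma}

\begin{proof}
  In this proof $K$ denotes various constants which do not depend on
  $R$, $\eps$, $\eta$, $n$, and $\kappa>1$ is a constant which may be
  decreased several times.

  \emph{A metric.} The map $f$ expands its orbifold metric on the
  Julia set \cite[Section~19]{Mi2}. This gives a continuous function
  $m:[-\rho,\rho]\to(0,\infty]$, infinite only at the points $v_k$,
  $k\ge1$, such that $m(f(x))|2x|\ge\kappa m(x)$ for $x\ne0$. The
  critical orbit ends in a repelling cycle, so there is also a finite
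  positive continuous function $m_0$ which satisfies this inequality
  in a neighbourhood of $\{v_k:k\ge1\}$. Put $m_\eps=\min(m,Mm_0)$.
  Outside the neighbourhood $m$ is bounded. Hence, if $M\ge1$ is large
  in terms of $\eps$, then
  $$
  m_\eps(f(x))|2x|\ge\kappa m_\eps(x)\quad\mbox{for }|x|\ge\eps,
  \qquad K^{-1}\le m_\eps\le m .
  $$
  Let $N_k=m_\eps(x_k)|\xi_k|$.

  \emph{Free steps.} If the vector is horizontal at time $k$, then
  $\xi_{k+1}/\xi_k=2x_k+O(\eta)$. If also $|x_k|\ge\eps$, then it is
  horizontal at time $k+1$, and $N_{k+1}\ge\kappa N_k$.

  \emph{Passages through a fold.} Shift the time so that $|x_0|<\eps$,
  and suppose that the vector is horizontal at time $-1$. We have
  $x_{-1}=\omega\sqrt{a_0}+O(\eps)$, $x_1=-a_0+O(\eps)$ and
  $\xi_0/\xi_{-1}=2\omega\sqrt{a_0}+O(\eps)$. Since
  $b/\sigma\to\beta_\infty$,
  $$
  \xi_2=2x_1\Bigl(2x_0-b\frac{\xi_{-1}}{\xi_0}-\frac b{2x_1}\Bigr)\xi_0
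  =4x_1\bigl(x_0-\sigma X_\omega+O(\eps\sigma)\bigr)\xi_0 .
  $$
  The point $(x_{-1},x_{-2})$ belongs to $H(\Sigma)\setminus B$, so
  its coordinate $U=\gamma_\omega(x_0-\sigma X_\omega)/\sigma$
  satisfies $|U|>\frac12$. With $s_1=|x_0|+|\sigma|$ this gives
  \begin{equation}\label{eq:fold}
    |\xi_2|\ge K^{-1}s_1|\xi_0|,\qquad |\xi_1|\le Ks_1|\xi_0| .
  \end{equation}
  So the vector is horizontal at time $2$. Two passages are at least
  three steps apart, and the first claim follows by induction. Notice
  also that $N_{-1}$ is comparable with $|\xi_0|$, because $m$ is
  finite at $\pm\sqrt{a_0}$. We call the passage \emph{deep} if
  $|U|<R$ and \emph{shallow} otherwise.

  \emph{Shallow passages.} Put $s_2=x_0^2+|\sigma|$. The numbers
  $x_1-v_1$, $a-a_0$ and $b$ are $O(s_2)$. Fix a small constant
  $\theta_0$, independent of $R$ and $\eps$, and let $j$ be the first
  index with $s_2|\Delta_j|>\theta_0$. Then
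  $\sum_{i\le j}s_2|\Delta_i|\le K\theta_0$. The recursion
  (\ref{eq:w}) with $s_2$ in place of $\sigma$ shows that
  $|x_i-v_i|\le Ks_2|\Delta_i|$ for $1\le i\le j$. In particular,
  $|x_i|\ge\eps$ for these $i$. Starting from (\ref{eq:fold}) we get
  by induction
  $$
  \xi_{i+1}/\xi_i=2v_i+O(s_2\Delta_i),\qquad 2\le i<j .
  $$
  Hence $|\xi_j|\ge K^{-1}|\Delta_j\xi_2|$. For a shallow passage
  $|x_0|\ge K^{-1}R|\sigma|$, and so
  \begin{equation}\label{eq:shallow}
    \frac{N_j}{N_{-1}}\ge\frac{s_1}{Ks_2}\ge\frac1{K(\eps+R^{-1})} .
  \end{equation}

  \emph{Deep passages.} In the coordinates $(U,y)$ the vector at time
  $-1$ is $(dU,dy)=(\gamma_\omega\xi_0/\sigma,\ \xi_{-2})$, so
  $|dy|\le K\eta|dU|$. By Lemma~\ref{lm:return} the map $G$ multiplies
  $dU$ by $2U+O(\eta)+o(1)$. The modulus of this number is at least
  $\kappa$, since $|U|\ge r_c>\frac12$. The image under $G$ is the
  starting point of another passage. At the start of any passage $N$
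  is comparable with $|\sigma\,dU|$. So a run of $i$ consecutive deep
  passages multiplies $N$ by at least $K^{-1}\kappa^i$.

  Now cut the orbit into blocks: shallow passages (from time $-1$ to
  $j$), deep passages (one application of $G$), and the remaining free
  steps. Each finite maximal run of deep passages is followed by a
  shallow one. If $R$ and $1/\eps$ are large, the gain
  (\ref{eq:shallow}) is more than twice the constant lost in such a
  run. So $N$ grows exponentially in the number of blocks. For fixed
  $n$ the blocks have bounded length and $DH^{-1}$ is bounded, which
  proves the second claim.
\end{proof}

\begin{lemma}\label{lm:hyp}
  The set $\Lambda_e$ is a locally maximal hyperbolic set of saddle
  type. Its unstable direction is horizontal at the points with
  $|y|\ge\eps$. The maps $H|_{\Lambda_e}$, $e\in E$, are all
  topologically conjugate.
\end{lemma}

\begin{proof}
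  Any orbit in $\Sigma$ reaches a time with $|x_k|,|x_{k+1}|\ge\eps$
  in at most two steps. So, by Lemma~\ref{lm:cone}, the larger
  singular value of $DH^k$ grows exponentially, uniformly on
  $\Lambda_e$. The product of the singular values is $|b|^k<1$. A
  uniform exponential gap between the singular values implies a
  dominated splitting \cite{BG}, and here the splitting is
  hyperbolic. The unstable direction is a limit of forward images of
  horizontal vectors, which gives the second claim.

  The set $\Lambda_e$ is the maximal invariant set of
  $\Sigma\setminus B$ and lies in the interior of that set. If $e'$ is
  close to $e$, then the hyperbolic continuation of $\Lambda_e$ is
  therefore contained in $\Lambda_{e'}$. By compactness $\Lambda_{e'}$
  lies in a small neighbourhood of $\Lambda_e$, so it coincides with
  the continuation, by the structural stability of locally maximal
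  hyperbolic sets \cite[Chapter~18]{KH}. It remains to recall that $E$
  is connected.
\end{proof}

\section{Closed and leaking traps (proof of Proposition~\ref{pr:key})}
\label{sec:entropy}

We will use two periodic orbits in $\Lambda_e$. The first is the fixed
point $Q$ close to $(o_1,o_1)$. To get the second, compose the limit
maps of Lemma~\ref{lm:return} along the cycle of $\tau$. For a class
$c$ in the cycle, $(p_c,z_c)$ is a hyperbolic fixed point of the
composition: one eigenvalue is $0$, and the other is the product of
the numbers $2p_c>1$ over the cycle. So $H$ has a periodic orbit $P$
with points $P_c$ whose coordinates $(U,y)$ tend to $(p_c,z_c)$. It
avoids $B$ by the remark after Lemma~\ref{lm:return}. In these
coordinates $W^u_\loc(P_c)$ converges in $C^1$ to a segment of the
line $y=z_c$, and $W^s_\loc(P_c)$ converges to an arc of the curve
$U^2+A_\omega(e,y)=p_{\tau c}$, which is transverse to this line.

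By a \emph{basic set} we mean a transitive locally maximal hyperbolic
set.

\begin{lemma}\label{lm:basic}
  The non-wandering set $\Omega_e$ of $H|_{\Lambda_e}$ is a single
  basic set.
\end{lemma}

\begin{proof}
  By Lemma~\ref{lm:hyp} it is enough to consider one parameter
  $e\in E_0$. Then (\ref{eq:r}) gives
  \begin{equation}\label{eq:trap}
    G(B_c\cap H(\Sigma))\subset B_{\tau c}\cap H(\Sigma).
  \end{equation}
  So an orbit in $H(\Sigma)$ which enters $B$ cannot converge to
  $\Lambda$. The unstable manifolds of periodic orbits of $\Lambda$
  lie in $H(\Sigma)$, and therefore any heteroclinic orbit between two
  of these periodic orbits belongs to $\Lambda$. By the spectral
  decomposition theorem it suffices to show, for every periodic orbit
  $O\ne P$ in $\Lambda$, that $W^u(P)$ meets $W^s(O)$ and $W^u(O)$
  meets $W^s(P)$.

  We begin with three observations. First, the five points of $F$ are
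  not periodic. So there is $\eps_1>0$, depending only on $f$, such
  that among any six consecutive terms $x_k$ of an orbit in $\Sigma$
  one is at a distance at least $\eps_1$ from $F$. We assume that
  $\eps$ is much smaller than $\eps_1$. On $\Lambda$ the coordinate
  $x$ is within $o(1)$ of $I$. Hence $O$ contains a point
  $w=(\bar x,\bar y)$ with $\bar x\in I$ and
  $\mathrm{dist}(\bar x,F)\ge\eps_1$.

  Next, call an arc in $H(\Sigma)$ \emph{long} if its projection to
  the $x$-axis contains $[v_1+\eps,v_2-\eps]$. If the projection of an
  arc in $\Sigma$ has length bounded below independently of $n$, then
  by the second condition of admissibility a bounded iterate of the
  arc is long. A long arc passes through a point with $x<0$ and $U=0$,
  so it meets $B$.

  Finally, suppose that an arc in $H(\Sigma)$ meets $B_c$ and is not
  contained in $V_c$. It has a subarc in the closure of $V_c$ along
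  which $|U|$ runs from $r_c$ to $R$. The image of this subarc under
  $G$ lies in the strip $y=z_{\tau c}+o(1)$ and joins $U<r_{\tau c}$
  to $U>p_{\tau c}+1$. So it crosses $W^s_\loc(P_{\tau c})$, and the
  original arc meets $W^s(P)$.

  \emph{Step 1: $W^u(P)$ contains a long arc.} Let $\ell<\infty$ be
  the supremum of $|X|$ over the curves $W^u(P_c)$. In the limit map
  the points to the right of $p_c$ escape to infinity, so
  $\ell\to\infty$ as $n\to\infty$. Let $L<\ell$ be large and
  $L\le\theta|\sigma|^{-1/2}$. One of the curves $W^u(P_c)$ reaches
  $|X|=L$, and the first point where it does so is in the same
  half-plane as $P_c$, because $|\sigma X|>1$ on the $y$-axis in
  $\Sigma$. The map $G$ sends this point to $W^u(P_{\tau c})$. By the
  second part of Lemma~\ref{lm:return},
  $$
  \ell\ge\tfrac12\min_\omega|D_\omega|\cdot
  \min\bigl(\ell,\theta|\sigma|^{-1/2}\bigr)^2 .
  $$
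  As $\ell$ is large, this forces $|\sigma|\ell$ to be bounded below.
  Since $\sigma X$ is the first coordinate of $H$, one of the curves
  $H(W^u(P_c))$ has a projection of definite length, and the claim
  follows.

  \emph{Step 2: $W^u(P)$ meets $W^s(O)$.} Let $\Pi$ be the rectangle
  $|x-\bar x|\le\eps_1/2$, $|y|\le\rho$. The forward orbit of any
  point of $W^s(w)\cap\Pi$ satisfies the assumptions of
  Lemma~\ref{lm:cone}. So the tangent to $W^s(w)$ is not horizontal in
  $\Pi$, that is, $|dx|<|\sigma\,dy|/\eta$. A branch of $W^s(w)$ which
  stayed in $\Pi$ would thus have finite length. On the other hand it
  is invariant under an iterate of $H$, so it would be contained in
  $\Lambda$, and by hyperbolicity its length would be infinite. Hence
  $W^s(w)$ contains an almost vertical arc joining the top and the
  bottom of $\Pi$. This arc meets every long arc.

  \emph{Step 3: $W^u(O)$ meets $B$.} Otherwise
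  $W^u(O)\subset\Lambda$, and $W^u(H(w))$ has infinite length. By
  Lemma~\ref{lm:hyp} it is a Lipschitz graph over the $x$-axis as long
  as $|y|\ge\eps$. So it reaches $|y|=\eps$, starting from
  $|y|=|\bar x|\ge\eps_1$. Then the projection of $W^u(w)$ to the
  $x$-axis has length at least $\eps_1/2$. Therefore $W^u(O)$ contains
  a long arc and meets $B$, a contradiction.

  \emph{Step 4: $W^u(O)$ meets $W^s(P)$.} Take an arc of $W^u(O)$
  joining a point $w'\in O$ to a point of some $B_c$. If
  $w'\notin V_c$, we use the third observation. If $w'\in V_c$, we
  apply $H^{n+k_\omega}$ and obtain, by (\ref{eq:trap}), an arc
  joining $G(w')$ to a point of $B_{\tau c}$. Then we repeat the
  argument. Suppose that this never stops. Then the $G$-orbit of $w'$
  stays in $\bigcup(V_c\setminus B_c)$. By (\ref{eq:r}) we have
  $U\ge r_c$ on this orbit after the first step, and then
  $$
  |U\circ G-p_{\tau c}|\ge(r_c+p_c)|U-p_c|-o(1).
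  $$
  Since $r_c+p_c>1$ and $U$ remains bounded, $U-p_c=o(1)$ along the
  orbit. By (\ref{eq:thin}) the orbit stays $o(1)$-close to the points
  $P_c$ in the coordinates $(U,y)$. These points form a hyperbolic
  cycle of $G$, uniformly in $n$, so $O=P$. This case was excluded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:key}]
  Let $h_n$ be the entropy of $H|_{\Lambda_e}$, which is also that of
  $H|_{\Omega_e}$. By Lemma~\ref{lm:hyp} it does not depend on $e$,
  and clearly $h\circ\mu_n\ge h_n$ on $E$.

  Let $e\in E_0$. An ergodic measure on $\Sigma$ which is not
  supported on $\Lambda_e$ gives positive mass to $B$. By
  (\ref{eq:trap}) its typical orbit consists of consecutive
  applications of $G$ at points of $B$. In the coordinates $(U,y)$ the
  derivative of $G$ at these points is bounded independently of $n$,
  while each application takes more than $n$ steps. So the Lyapunov
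  exponents of the measure are at most $O(1/n)$, and by Ruelle's
  inequality so is its entropy. As $h(\mu_n(e))\to h(a_0,0)>0$, the
  variational principle gives $h(\mu_n(e))=h_n$.

  Let $e\in E_1$, and let $c\ne(+,+)$ be a class with
  $A_c<-p_{\tau c}$. The curve $W^u_\loc(Q)$ converges in $C^1$ to an
  arc of the parabola $x=f(y)$. By Lemma~\ref{lm:regular} the point
  $z_c$ has regular preimages arbitrarily close to $o_1$. Hence
  $W^u(Q)$ contains a graph $x=g_n(y)$ over a neighbourhood of $z_c$,
  with $g_n\to f$ in $C^1$. On this graph $\sigma X$ converges in
  $C^1$ to $f^2(y)$, which has a simple zero at $z_c$. So in the
  coordinates $(U,y)$ the manifold $W^u(Q)$ contains a graph over
  $|U|\le R$ which converges in $C^1$ to the segment $y=z_c$. Its
  image under $G^2$ converges in $C^1$ to the curve
  $$
  U\mapsto\bigl((U^2+A_c)^2+A_{\tau c},\ z_{\tau^2c}\bigr).
  $$
  At $U_*=\sqrt{-p_{\tau c}-A_c}>0$ this curve passes through
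  $(p_{\tau^2c},z_{\tau^2c})$ with non-zero velocity. So for large $n$
  there is a transverse intersection of $W^u(Q)$ and $W^s(P)$ with
  coordinates close to $(U_*,z_c)$. By (\ref{eq:r}) we have $U_*<r_c$,
  so this point lies in $B_c$ and does not belong to $\Omega_e$. Both
  $P$ and $Q$ lie in the basic set $\Omega_e$, and Lemma~\ref{lm:gain}
  gives $h(\mu_n(e))>h_n$. Since $E_1$ is compact, the required size
  of $n$ is uniform.
\end{proof}

\section{Proof of the main results (Theorems~\ref{th:wells}
  and~\ref{th:components})}
\label{sec:main}

It remains to find a scheme to which Lemma~\ref{lm:lens} applies.

\begin{lemma}\label{lm:tune}
  There are swallow schemes with $1.8\le d_-\le1.85$, $d_+\le0.03$,
  and with either sign of $\beta_\infty$.
\end{lemma}

\begin{proof}
  For a swallow scheme formula (\ref{eq:d}) becomes
  \begin{equation}\label{eq:dd}
    d_-=\frac{\zeta_-}{4a_0^{3/2}}\,
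    \bigl|D_-^2D_+(t_--t_+)^3\bigr|^{2/3},\qquad
    \frac{d_+}{d_-}=\frac{\zeta_+}{\zeta_-}\,
    \Bigl|\frac{D_+}{D_-}\Bigr|^{2/3}.
  \end{equation}
  Define $M>0$ by $\zeta_-M^{2/3}=1.825\cdot4a_0^{3/2}$. We claim that
  arbitrarily close to $0$ there are precritical points $x$ of class
  $(+,-)$ whose orders $l$ satisfy
  \begin{equation}\label{eq:x}
    \bigl|\log\bigl(|x|^3Df^l(x)^2\bigr)-\log M\bigr|<0.012 .
  \end{equation}

  Take a small $u_*\ne0$ of the same sign as the numbers $\sigma_n$,
  and a small interval $J\subset I$ around $\psi(u_*)$. By
  Lemma~\ref{lm:similar} the maps $u\mapsto f^{n-1}(v_1+\sigma_nu)$
  converge to $\psi$. So on $J$ they have inverse branches $u_n$ which
  converge to $\psi^{-1}$ in $C^1$. For $y\in J$ the point
  $x=\sqrt{\sigma_nu_n(y)}$ satisfies $f^n(x)=y$ and
  $$
  |x|^3Df^n(x)^2=4|\sigma_n|^{1/2}\,\frac{|u_n(y)|^{5/2}}{u_n'(y)^2}.
  $$
  If $J$ is small and $n$ is large, the logarithm of this expression
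  differs by less than $0.001$ from a number
  $\frac12\log|\sigma_n|+\mathrm{const}$, which does not depend on $y$
  and tends to $-\infty$. Write this number as $\log M-2L$ and choose
  $y$ by Lemma~\ref{lm:dense}. Then $x$ satisfies (\ref{eq:x}), and so
  does $-x$. Letting $n\to\infty$ proves the claim.

  Now fix any landing $(t_+,k_+)$ of class $(-,+)$. For $x$ as above
  let $t_-$ be the solution of $\psi_{k_+}(t_-)=x$ close to $t_+$, and
  put $k_-=k_++l$. This is a landing of class $(+,-)$. As $x\to0$,
  $$
  t_--t_+=\frac{x}{D_+}(1+o(1)),\qquad D_-=D_+Df^l(x)(1+o(1)),
  $$
  so $|D_-^2D_+(t_--t_+)^3|=|x|^3Df^l(x)^2(1+o(1))$. By (\ref{eq:dd})
  and (\ref{eq:x}) we get $|\log(d_-/1.825)|<0.01$ for small $x$,
  which puts $d_-$ in the required interval. Also (\ref{eq:x}) implies
  $|D_-|\to\infty$, and therefore $d_+\to0$. Replacing $x$ by $-x$
  changes the sign of $\beta_\infty$.
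\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wells}]
  Take an admissible $a_0\in J$ and fix a scheme given by
  Lemma~\ref{lm:tune}. Lemma~\ref{lm:lens} provides a closed
  topological disc $E$ in the plane of the parameter $e$. Let
  $E_1=\partial E$, and let $E_0\subset E$ be a small closed disc on
  which the model is closed. For large $n$ the sign of $b$ on
  $\mu_n(E)$ is that of $\sigma_n\beta_\infty$, and we can prescribe
  it. By Proposition~\ref{pr:key} the disc $\mu_n(E)$ is a well, and
  $h$ is minimal on $\mu_n(E_0)$. These wells converge to the point
  $(a_0,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:components}]
  For $j\ge1$ let $\mathcal U^\pm_j$ be the union of the interiors of
  the ranges of all wells contained in the strip $0<\pm b<1/j$. This
  set is open. We have just seen that for every admissible $a_0$ the
  strip contains wells converging to $(a_0,0)$. By the continuity of
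  $h$ their ranges converge to $h(a_0,0)$. So $\mathcal U_j^\pm$ is
  dense in $(\log\varphi,\log2)$.

  If $s$ belongs to the range of a well, then the isentrope of level
  $s$ has a compact component in this well. Hence it is disconnected
  for $s\in\mathcal U_1^+\cap\mathcal U_1^-$. By Baire's theorem the
  intersection of all the sets $\mathcal U^\pm_j$ contains a dense
  $G_\delta$ subset of $(\log\varphi,\log 2)$. Each of our wells is at
  a positive distance from the line $b=0$. So a level in this subset
  belongs to the ranges of infinitely many pairwise disjoint wells in
  each of the strips $0<\pm b<\eps$.
\end{proof}

\section{Case of constant Jacobian (proof of Theorem~\ref{th:fixed})}
\label{sec:fixed}

Take an admissible $a_0\in J$ and fix the sign of $b$. Let $c_*$ be
the class $(-,+)$ if $b>0$ and the class $(+,-)$ if $b<0$. Denote its
first sign by $\omega_*$. Consider a simple scheme whose landing has
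class $c_*$ and derivative $D$. Then $b=\sigma_n^2e_2$ and
$A_c=D^2T_\omega(e)$. So $A_c$ takes some value $A$ on the two classes
with first sign $\omega_*$, and the value $A-d$ on the other two,
where
$$
d=2\sqrt{a_0}\,D^2|b|/\sigma_n^2 .
$$
Let $E$ be the set of parameters $e$, with $e_2$ of the chosen sign,
for which
$$
A=p-p^2,\qquad 0.55\le p\le1.45,\qquad 0.85\le d\le0.95 .
$$
A frame is given by $p_c=p$ on the first two classes and by
$p_c=\sqrt{p^2+d}$ on the other two. The model is closed if
$2p-p^2>d$, in particular for $p=1$. It is leaking, through the class
$(-\omega_*,-)$, if $2p-p^2<d$. This happens for $p=0.55$ and for
$p=1.45$, where $2p-p^2=0.7975$. For fixed $b$ and $n$ the parameter
$a$ is a strictly monotone function of $p$. So
Proposition~\ref{pr:key} gives the conclusion of the theorem for every
$b$ of the chosen sign such that
\begin{equation}\label{eq:b}
  0.85\le2\sqrt{a_0}\,D^2|b|/\sigma_n^2\le0.95
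\end{equation}
for some $n$ larger than a constant depending on the scheme.

We show that finitely many schemes take care of all small $b$. Apply
Lemma~\ref{lm:dense} to a small neighbourhood of $v$, where the
derivative of $\psi^{-1}$ is close to $1$, and let $L$ run through a
fine finite net in an interval of length $\log\lambda$. We obtain
finitely many landings of class $c_*$ such that every real number is,
modulo $\log\lambda$, within $0.02$ of one of the numbers $\log|D|$.
The numbers $\sigma_n$ form a geometric progression with ratio
$1/\lambda$. So for every small $b$ we can choose one of these
landings and an index $n$ for which the middle term of (\ref{eq:b})
lies between $0.9\exp(-0.04)$ and $0.9\exp(0.04)$. Then (\ref{eq:b})
holds, and $n\to\infty$ as $b\to0$. \hfill$\Box$

\section{Appendix}
\label{sec:appendix}

The two facts below are known. We include the arguments for the
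reader's convenience.

\begin{lemma}\label{lm:cont}
  The function $h$ is continuous on
  $[1,2]\times[-\frac1{10},\frac1{10}]$.
\end{lemma}

\begin{proof}
  At parameters with $b\ne0$ lower semi-continuity follows from
  Katok's approximation of entropy by horseshoes \cite{Ka}. At $b=0$
  it follows from the theorem of Misiurewicz and Zgliczy\'nski
  \cite{MZ} that small perturbations of $(x,y)\mapsto(f_a(x),0)$ have
  compact invariant sets of entropy at least $\htop(f_a)-o(1)$. The
  H\'enon map becomes such a perturbation after $y$ is multiplied by
  $\sqrt{|b|}$.

  By the theorems of Yomdin and Newhouse \cite{Yo,Ne}, entropy is
  upper semi-continuous on the space of $C^\infty$ self-maps of a
  compact manifold. To apply this, take smooth functions $g_1$, $g_2$
  of period $40$. Let them equal $x^2$ and $x$ for $|x|\le3$, and $10$
  and $0$ for $4\le|x|\le20$, and let $9\le g_1\le10$, $|g_2|\le4$ in
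  between. Consider the map $(x,y)\mapsto(g_1(x)-a-bg_2(y),x)$ of the
  torus $(\R/40\Z)^2$. Each of its orbits which leaves $|x|\le3$ lands
  on the fixed point $(10-a,10-a)$. All bounded orbits of $H_{a,b}$
  lie in $[-3,3]^2$, so the entropy of the torus map is $h(a,b)$.
\end{proof}

\begin{lemma}\label{lm:gain}
  Let $\Omega$ be a basic set of $H_{a,b}$, $b\ne0$, containing
  periodic orbits $P$ and $Q$. If $W^u(Q)$ and $W^s(P)$ intersect
  transversally at a point $w\notin\Omega$, then
  $h(a,b)>\htop(H_{a,b}|_\Omega)$.
\end{lemma}

\begin{proof}
  Let $s$ be the entropy of $\Omega$. The union of $\Omega$ and the
  orbit of $w$ is a compact hyperbolic set, in which $w$ is isolated.
  For small $\delta$ its $\delta$-pseudo-orbits are closely shadowed
  by true orbits. Fix $p\in P$. Since $\Omega$ is transitive, there is
  a $\delta/2$-pseudo-orbit from $p$ to $p$ which passes through $w$
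  once. Let $l$ be its length. A Markov partition of $\Omega$ shows
  that there are $m$ and $K$ such that for all large $j$ the number
  $N_j$ of fixed points of $H^{jm}_{a,b}|_\Omega$ within $\delta/2$ of
  $p$ satisfies $K^{-1}\exp(jms)\le N_j\le K\exp(jms)$.

  Follow one of these periodic points for $jm$ steps, and then the
  pseudo-orbit through $w$. Such blocks can be concatenated freely.
  Different concatenations are shadowed by uniformly separated orbits,
  because the visits to $w$ mark the blocks and $\Omega$ is expansive.
  The number of concatenations grows with the length at the
  exponential rate $-\log z$, where $z$ is the positive root of
  $\sum_jN_jz^{jm+l}=1$. This series converges for $z<\exp(-s)$ and
  diverges at $z=\exp(-s)$, so $-\log z>s$.
\end{proof}

\begin{thebibliography}{BvS15}

\bibitem[AI18]{AI} Z.~Arai and Y.~Ishii. On parameter loci of the
  H\'enon family. \emph{Comm. Math. Phys.} 361, 2018.

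\bibitem[B+23]{Problems} P.~Berger, E.~Bedford, F.~Bianchi et al.
  H\'enon maps: a list of open problems. arXiv:2312.03907.

\bibitem[BB04]{BB} K.~Brucks and H.~Bruin. \emph{Topics from
    one-dimensional dynamics}. Cambridge University Press, 2004.

\bibitem[BC91]{BC} M.~Benedicks and L.~Carleson. The dynamics of the
  H\'enon map. \emph{Ann. of Math.} 133, 1991.

\bibitem[Ber18]{Be} P.~Berger. Zoology in the H\'enon family: twin
  babies and Milnor's swallows. arXiv:1801.05628.

\bibitem[BG09]{BG} J.~Bochi and N.~Gourmelon. Some characterizations
  of domination. \emph{Math. Z.} 263, 2009.

\bibitem[BS06]{BS} E.~Bedford and J.~Smillie. Real polynomial
  diffeomorphisms with maximal entropy: II. Small Jacobian.
  \emph{Ergodic Theory Dynam. Systems} 26, 2006.

\bibitem[BvS13]{BvS2} H.~Bruin and S.~van Strien. On the structure of
  isentropes of polynomial maps. \emph{Dyn. Syst.} 28, 2013.

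\bibitem[BvS15]{BvS} H.~Bruin and S.~van Strien. Monotonicity of
  entropy for real multimodal maps. \emph{J. Amer. Math. Soc.} 28,
  2015.

\bibitem[DH85]{DH} A.~Douady and J.~H.~Hubbard. On the dynamics of
  polynomial-like mappings. \emph{Ann. Sci. \'Ecole Norm. Sup.} 18,
  1985.

\bibitem[IS98]{IS} Y.~Ishii and D.~Sands. Monotonicity of the Lozi
  family near the tent-maps. \emph{Comm. Math. Phys.} 198, 1998.

\bibitem[Kat80]{Ka} A.~Katok. Lyapunov exponents, entropy and periodic
  orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51, 1980.

\bibitem[KH95]{KH} A.~Katok and B.~Hasselblatt. \emph{Introduction to
    the modern theory of dynamical systems}. Cambridge University
  Press, 1995.

\bibitem[KKY92]{KKY} I.~Kan, H.~Ko\c{c}ak and J.~A.~Yorke.
  Antimonotonicity: concurrent creation and annihilation of periodic
  orbits. \emph{Ann. of Math.} 136, 1992.

\bibitem[Koz19]{Ko} O.~Kozlovski. On the structure of isentropes of
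  real polynomials. arXiv:1901.06906.

\bibitem[Lev02]{Le} G.~Levin. On an analytic approach to the Fatou
  conjecture. \emph{Fund. Math.} 171, 2002.

\bibitem[Mil92]{Mi1} J.~Milnor. Remarks on iterated cubic maps.
  \emph{Experiment. Math.} 1, 1992.

\bibitem[Mil06]{Mi2} J.~Milnor. \emph{Dynamics in one complex
    variable}, third edition. Princeton University Press, 2006.

\bibitem[MT88]{MTh} J.~Milnor and W.~Thurston. On iterated maps of the
  interval. In \emph{Dynamical systems}, Lecture Notes in Math. 1342.
  Springer, 1988.

\bibitem[MT00]{MTr} J.~Milnor and C.~Tresser. On entropy and
  monotonicity for real cubic maps. \emph{Comm. Math. Phys.} 209,
  2000.

\bibitem[MZ01]{MZ} M.~Misiurewicz and P.~Zgliczy\'nski. Topological
  entropy for multidimensional perturbations of one-dimensional maps.
  \emph{Internat. J. Bifur. Chaos} 11, 2001.

\bibitem[New89]{Ne} S.~Newhouse. Continuity properties of entropy.
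  \emph{Ann. of Math.} 129, 1989.

\bibitem[Tan90]{Tan} Tan Lei. Similarity between the Mandelbrot set
  and Julia sets. \emph{Comm. Math. Phys.} 134, 1990.

\bibitem[Yom87]{Yo} Y.~Yomdin. Volume growth and entropy.
  \emph{Israel J. Math.} 57, 1987.

\end{thebibliography}

\end{document}
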